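\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\tr}{tr}

\title{Primes in almost all short intervals through larger scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that almost all intervals of length $X^{1/63+\varepsilon}$ in $[X,2X]$ contain primes in any fixed reduced residue class. The main ingredient is a mean value estimate for products of Dirichlet polynomials with arbitrary coefficients, obtained by moving the longer factor to larger and larger scales.
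\end{abstract}

\maketitle

\section{Introduction}

The purpose of this article is to establish the following result.

\begin{teo}\label{main}
Fix $1/63<\theta<1$, $C>0$ and coprime integers $a,q_0\ge1$, and let $H=X^\theta$. Then, for every $x\in[X,2X]$ outside a set of measure $O(X(\log X)^{-C})$, the interval $(x,x+H]$ contains at least
$$\frac{H}{200\,\varphi(q_0)\log X}$$
primes congruent to $a$ modulo $q_0$.
\end{teo}

For bounded multiplicative functions, intervals of length $X^\varepsilon$ are understood on average by the work of Matom\"aki and Radziwi\l\l\ \cite{MR}, even in the presence of arbitrary linear phases \cite{MRT,W}. Those arguments rely on small prime factors, and the corresponding problem for the primes has proved harder. For $q_0=1$, Selberg \cite{S} obtained the exponent $19/77$, and Guth and Maynard \cite{GM} proved an asymptotic formula for $\theta>2/15$. Lower bounds were obtained by Harman \cite{H1} for $\theta>1/10$, by Watt \cite{Wa1} for $\theta>1/14$ and, in 1996, by Jia \cite{J} for $\theta>1/20$. Li \cite{L} lowered this to $1/21.5$, and to $1/22$ in a later preprint.

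The very recent preprint \cite{R} refers to a proof of the Riemann hypothesis for the zeta function, which we have not examined. By \cite{S}, it would give far more than Theorem \ref{main} when $q_0\le2$. For every other modulus, Selberg's argument needs the Riemann hypothesis for Dirichlet $L$-functions. We use no zero-free region beyond that of Vinogradov and Korobov. Our main estimate concerns arbitrary coefficients, and we know no way of deducing it from the generalised Riemann hypothesis.

\begin{teo}\label{typeII}
Fix $0<\theta<1/2$ and $\varepsilon>0$, and write $H=X^\theta$ and $T=X/H$. Let $X^\varepsilon\le N\le M$ with $MN\sim X$, and let
$$A(t)=\sum_{M\le m\le2M}a_mm^{-1-it},\qquad B(t)=\sum_{N\le n\le2N}b_nn^{-1-it}$$
have divisor bounded coefficients. Assume one of the following.
\begin{enumerate}
\item[(i)] $N\le HX^{-\varepsilon}$.
\item[(ii)] The $b_n$ are supported on primes and, for some fixed integer $k\ge2$,
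$$N\lesssim X^{1/(2k+1)}\quad\text{and}\quad N\le H^{3k}X^{-\varepsilon}.$$
\item[(iii)] The $b_n$ are supported on integers with no prime factor below $X^\varepsilon$, and $N^2H^3\ge X^{1+\varepsilon}$.
\end{enumerate}
Then there is a constant $\sigma<2$, depending only on $\theta,\varepsilon$ and $k$, such that
\begin{equation}\label{Lp}
\int_{-T}^T|A(t)B(t)|^\sigma\,dt\lesssim(\log X)^{O(1)}.
\end{equation}
\end{teo}

With $\sigma=2$, (\ref{Lp}) is the mean value theorem. Any smaller exponent forces the mean square to come from the large values of $AB$, which is what a Type II estimate requires. Case (i) is classical, and large value estimates extend it to roughly $N\le H^2$ (see \cite[Lemma 3.1]{L}). For small $\theta$, case (ii) replaces the range $X^{2\theta}$ by about $X^{\sqrt{3\theta/2}}$. For Theorem \ref{main} we take $k=3$, so that $N$ may be almost as large as $H^9$.

By duality, the problem is to understand $D(y)=\sum_nb_nn^{-1}G(y/n)$ at the integers $y\sim M$, where $G$ varies at relative scale $1/T$. The mean square of $D$ over real $y$ is controlled by $B$. If $M>T$ the integers sample $D$ correctly, but for $N>H$ they are too sparse for this to be automatic. Taking our cue from Walsh \cite{W}, we transport the problem to a larger scale. We show that $|D|^2$ has essentially the same average on $\Z$ as on $s^{-1}\Z$, for a suitable prime $s$. This replaces $M$ by $sM$ while keeping $N$ and $T$ fixed, and after boundedly many steps we have $M>T$.

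The two averages are compared through a third one. If $m\approx yn_1n_2$, then the points $m/n_1,m/n_2$ attached to $m$ are also the points $yn_2,yn_1$ attached to $y$. We take $y=c/q$ with $q$ slightly below $NH$, which leads to the equation
\begin{equation}\label{eq}
mq=cn_1n_2+u
\end{equation}
with $u$ small. It defines one sparse graph on the integers $n\sim N$ when $c/q$ is fixed, and another when $m$ is fixed. We prove that almost all of these graphs are expanders. Counting the solutions of (\ref{eq}) in both ways then identifies the average over $m$ with an average over $c/q$, and we can arrange for $\Z$ and $s^{-1}\Z$ to produce the same fractions.

Deducing global expansion from that of such local graphs is in the spirit of Garland's method \cite{Ga}, and the free choice of fractions recalls Jutila's circle method \cite{Ju}. Our use of traces and the Chinese remainder theorem is related to the work of Helfgott and Radziwi\l\l\ \cite{HR}. The sieve is Harman's \cite{H2}, with a minorant in the style of \cite{DFI,FM}.

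We fall short of the full analogue of \cite{MRT,W} for the primes. Theorem \ref{main} is a lower bound, it involves no supremum over phases, and it does not reach $H=X^\varepsilon$. The exponent is limited by the fact that an integer $m\sim M$ has independent residues modulo only $\log M/\log N$ primes of size $N$.

\subsection{Notation}
By $Y\lesssim Z$ or $Y=O(Z)$ we mean $|Y|\le CZ$, where $C$ may depend on all the fixed parameters, and $Y\sim Z$ stands for $Y\lesssim Z\lesssim Y$. We assume $X$ is large and put $\cL=\log X$. A sequence is divisor bounded if it is $O(\tau(n)^{O(1)})$. Bold letters denote random variables, and $\|\cdot\|$ is the operator norm. The letter $\delta$ denotes a positive constant that may change between occurrences. We use freely the multiplicative large sieve and the continuous and discrete mean value theorems for Dirichlet polynomials \cite[Theorems 7.13, 9.1 and 9.4]{IK}.

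\section{Expansion from characters}

Let $\eta>0$ be a small constant and $P=\lfloor X^\eta\rfloor$. Let $\bh$ be uniform on the integers of $[1,P]$, let $\bp_1,\bp_2,\dots$ be uniform on the primes of $(P,2P]$, and let $\bp'_1,\bp'_2,\dots$ be uniform on the primes of $(2P,4P]$, all independent. For bounded $i\ge1$ and $j\ge0$ we write
$$\bu_i=\bh\,\bp_1\cdots\bp_i,\qquad\bv_j=\bp'_1\cdots\bp'_j.$$
This factorisation will serve as a substitute for square root cancellation in short character sums.

\begin{defi}
An integer $r>P^{1/2}$ is \emph{exceptional} if $|\E\chi(\bp_1)|>P^{-1/20}$ for some primitive character $\chi$ modulo $r$. A positive integer is \emph{good} if it has no exceptional divisor.
\end{defi}

\begin{lema}\label{exc}
For $R\le X^3$ there are $O(R^{1/2})$ exceptional integers up to $R$. Consequently, the sum of $1/q$ over the integers $q\le X^3$ that are not good is $O(P^{-1/4}\cL)$.
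\end{lema}

\begin{proof}
We may assume $R>P^{1/2}$. Choose $l$ with $R^2\le P^l<R^2P\le R^4$. By the large sieve, the sum of $|\E\chi(\bp_1)|^{2l}$ over the primitive characters of modulus at most $R$ is $O(X^{o(1)})$. Hence there are $O(X^{o(1)}P^{l/10})=O(R^{1/2})$ exceptional $r\le R$. Summing dyadically, the reciprocals of the exceptional $r\le X^3$ add up to $O(P^{-1/4})$, and the second claim follows.
\end{proof}

\begin{lema}\label{cayley}
Let $q,N\le X^3$ satisfy
\begin{equation}\label{size}
P^{i+j}\ge P^3\max(1,q/N)^2.
\end{equation}
Let $w$ be a positive integer, and assume that either $q$ or $w$ has no prime factor up to $2P$. Let $\phi_1,\phi_2$ be bounded by $1$ and supported on integers of $[N,2N]$ with no prime factor up to $2P$. Then
$$\Theta=q\sum_{n_1,n_2}\frac{\phi_1(n_1)\phi_2(n_2)}{n_1n_2}\,\Prob\big(q\mid w\bv_jn_1n_2+\bu_i\big)$$
is $O(X^{o(1)})$. If moreover $q$ is good and $(w,q)=1$, then
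$$\Theta=\sum_{n_1,n_2}\frac{\phi_1(n_1)\phi_2(n_2)}{n_1n_2}+O(X^{o(1)}P^{-1/20}).$$
\end{lema}

\begin{proof}
No prime divides all three of $q$, $\bu_i$ and $w\bv_jn_1n_2$. So the divisibility condition forces the last two to be coprime to $q$, and
$$\Theta=\frac q{\varphi(q)}\sum_{\chi\bmod q}\chi(-w)\Phi_1(\chi)\Phi_2(\chi)\,\E\chi(\bv_j)\,\E\bar\chi(\bu_i),\qquad\Phi_e(\chi)=\sum_n\frac{\phi_e(n)\chi(n)}n.$$
Let $l\ge0$ be least with $NP^l\ge q$. By (\ref{size}), $i+j\ge2l+1$. We set aside $\bp_1$ and choose two disjoint groups of $l$ of the remaining random primes. Let $\Pi_1(\chi),\Pi_2(\chi)$ be the expected values of $\chi$ at the products of these groups. Each $\Phi_e\Pi_e$ is a character sum of length $O(NP^l)$ with coefficients $O(X^{o(1)}/(NP^l))$. Orthogonality therefore gives
$$\frac q{\varphi(q)}\sum_{\chi\bmod q}|\Phi_e(\chi)\Pi_e(\chi)|^2\lesssim X^{o(1)}.$$
By Cauchy--Schwarz, any set of characters contributes to $\Theta$ at most $X^{o(1)}$ times the maximum of $|\E\chi(\bh)\,\E\chi(\bp_1)|$ on that set. This proves the first claim.

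Now let $q$ be good, and note that it has $O(1)$ prime factors exceeding $P$. If $\chi$ has conductor $1<r\le P^{1/2}$, then $|\E\chi(\bh)|\le\tau(q)r/P$ by M\"obius inversion. If $r>P^{1/2}$, then $\E\chi(\bp_1)\lesssim P^{-1/20}$. For the principal character, we have
$$\frac q{\varphi(q)}\Prob\big((\bh,q)=1\big)=1+O(X^{o(1)}/P),$$
and the coprimality conditions on $n_1,n_2$ and on the random primes can be dropped with an error of the same size.
\end{proof}

\section{Expansion from independent residues}

When $m$ is much larger than $N$, the characters modulo $m$ are too numerous to be useful. We rely instead on the independence of the residues of $m$ modulo different primes. We will need the matrix Rosenthal inequality \cite[Corollary 7.4]{MJ}.

\begin{lema}\label{ros}
Let $k\ge2$ be an integer and let $Y_1,\dots,Y_r$ be independent, bounded, positive semidefinite random matrices. Then
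$$\E\tr\Big(\sum_lY_l\Big)^k\lesssim\tr\Big(\sum_l\E Y_l\Big)^k+\sum_l\E\tr Y_l^k,$$
with a constant depending only on $k$.
\end{lema}

\begin{prop}\label{crt}
Fix $k\ge2$. Let $N>8P$, $N^{2k}\lesssim M$ and $2N<Q\le X$. Let $\cN$ be the set of primes in $[N,2N]$, and let $\lambda$ be a positive integer with no factor in $\cN$. Let $\bu=\bu_i$, and let $\bq$ be an independent uniformly chosen prime of $(Q,2Q]$. Write $E_m$ for the matrix with zero diagonal and entries
$$E_m(n_1,n_2)=n_1n_2\,\Prob(n_1n_2\mid m\lambda\bq-\bu)-1\qquad(n_1\ne n_2\in\cN).$$
Then, with $U=P^{i+1}$ and $\kappa=N/(QU)+1/N$,
$$\frac1M\sum_{m\le M}\frac{\|E_m\|}N\lesssim X^{o(1)}\Big(N\kappa^k+\frac NQ+\frac1N\Big)^{1/2k}.$$
\end{prop}

\begin{proof}
In this proof $\lesssim$ also absorbs factors $X^{o(1)}$. Let $\Omega$ be the set of values $(q,u)$ of $(\bq,\bu)$, with its probability measure. Every point of $\Omega$ has mass $\lesssim1/(QU)$. For $n\in\cN$, define $v_n\in L^2(\Omega)$ by
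$$v_n(q,u)=N^{-1/2}\big(n1_{n\mid m\lambda q-u}-1\big).$$
This vector depends only on $m$ modulo $n$. Let $\Gamma$ be the matrix $(\langle v_n,v_{n'}\rangle)$ with its diagonal replaced by zero. For $n\ne n'$ we have
$$E_m(n,n')=N\langle v_n,v_{n'}\rangle+N^{1/2}\langle v_n,1\rangle+N^{1/2}\langle v_{n'},1\rangle,$$
and so
\begin{equation}\label{split}
\|E_m\|/N\lesssim(\tr\Gamma^{2k})^{1/2k}+\Big(\sum_n\langle v_n,1\rangle^2\Big)^{1/2}.
\end{equation}

Both expressions in parentheses are nonnegative, and both are sums of periodic functions of $m$ with periods at most $(2N)^{2k}$. Choose $M_1\ge\max(M,(2N)^{2k})$ with $M_1=O(M)$. We majorise the condition $m\le M$ by $f(m/M_1)$, where $f\ge0$ is a fixed Schwartz function with Fourier transform supported in $(-1,1)$. By Poisson summation, the average of each expression is then bounded by a constant times its expectation when the residues of $m$ modulo the primes of $\cN$ are uniform and independent. From now on $\E$ refers to this model, in which the $v_n$ are independent.

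We begin with some pointwise bounds. The fractions $u/q$ with $(q,u)\in\Omega$ are distinct and of size $O(U/Q)$. If $d$ is $n$ or $nn'$, those with $d\mid m\lambda q-u$ are $d/(4Q^2)$-separated. Hence this event has probability $\lesssim1/(QU)+1/d$. It follows that
\begin{equation}\label{point}
\|v_n\|_1\lesssim N^{-1/2},\qquad\|v_n\|_2\lesssim1,\qquad\langle v_n,v_{n'}\rangle\lesssim\kappa\quad(n\ne n').
\end{equation}

Next consider the operator $\Sigma=\sum_n\E\,v_nv_n^*$ on $L^2(\Omega)$. Its kernel is
$$\frac1N\sum_{n\in\cN}\big(n1_{n\mid uq'-u'q}-1\big).$$
Expanding the congruence in characters, we get for every $g\in L^2(\Omega)$
$$\langle\Sigma g,g\rangle\lesssim\frac1N\sum_{n\in\cN}\sum_{\substack{\chi\bmod n\\\chi\ne\chi_0}}\Big|\int_\Omega g(q,u)\chi(u)\bar\chi(q)\Big|^2+\frac{\|g\|_2^2}N.$$
Cauchy--Schwarz in $u$ and the large sieve in $q$ now give
\begin{equation}\label{op}
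\|\Sigma\|\lesssim N/Q+1/N.
\end{equation}
Since $\E\sum_n\langle v_n,1\rangle^2=\langle\Sigma1,1\rangle$, this handles the second term of (\ref{split}).

Write $\Sigma=\Sigma_0+\Sigma_1$, where $\Sigma_0$ is the diagonal part. Then $\Sigma_0\ge0$ has norm $\lesssim\kappa$ and trace $O(N)$. Off the diagonal, $uq'-u'q$ is nonzero and has $O(1)$ factors in $\cN$, so $\Sigma_1$ has a bounded kernel. In particular, $\Sigma_1$ has bounded Hilbert--Schmidt norm, while $\|\Sigma_1\|\lesssim N/Q+\kappa$ by (\ref{op}). Using also (\ref{point}), we obtain
\begin{equation}\label{sig}
\tr\Sigma^{2k}\lesssim N\kappa^{2k-1}+(N/Q+\kappa)^{2k-2},\qquad\langle\Sigma v_n,v_n\rangle\lesssim\kappa.
\end{equation}

It remains to bound $\E\tr\Gamma^{2k}$, and for this we decouple as in \cite{BT}. The matrix $\Gamma$ is four times the average, over all $I\subseteq\cN$, of its restriction to $I\times(\cN\setminus I)$. By convexity of the Schatten norms it suffices to bound $\E\tr(S_1S_2)^k$ uniformly in $I$, where
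$$S_1=\sum_{n\in I}v_nv_n^*,\qquad S_2=\sum_{n\notin I}v_nv_n^*.$$
We condition on $S_2$ and apply Lemma \ref{ros} to the matrices $S_2^{1/2}v_nv_n^*S_2^{1/2}$ with $n\in I$. Since $\E S_1\le\Sigma$, this gives
$$\E\tr(S_1S_2)^k\lesssim\E\tr(\Sigma S_2)^k+\sum_{n\in I}\E\Big(\sum_{n'\notin I}\langle v_n,v_{n'}\rangle^2\Big)^k.$$
For the first term we apply the lemma to $\Sigma^{1/2}v_nv_n^*\Sigma^{1/2}$ with $n\notin I$. For the second we condition on $v_n$ and use its scalar case. Thus
$$\E\tr(S_1S_2)^k\lesssim\tr\Sigma^{2k}+\sum_n\E\langle\Sigma v_n,v_n\rangle^k+\sum_{n\ne n'}\E\langle v_n,v_{n'}\rangle^{2k}.$$
By (\ref{point}), the last sum is $\lesssim\kappa^{2k-2}\sum_n\E\langle\Sigma v_n,v_n\rangle$. So (\ref{sig}) shows that the right side is $\lesssim N\kappa^k+N/Q$. The result follows from (\ref{split}) and H\"older's inequality.
\end{proof}

\section{Moving to larger scales}

Let the notation and hypotheses be those of Theorem \ref{typeII}, and assume in this section that $|b_n|\le1$. We take $\eta$ sufficiently small in terms of $\theta,\varepsilon$ and $k$. By Lemma \ref{exc} we may fix a good prime $s\in(4P,8P]$.

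\begin{defi}
A smooth function $G$ on $(0,\infty)$ is \emph{admissible at scale $Y$} if it is supported in $[Y/(8N),8Y/N]$ and satisfies $|G(x)|\le1$ and $|xG'(x)|\le T$. For such a function we write
$$D(y)=\sum_n\frac{b_n}nG(y/n),\qquad D^*(y)=\sum_n\frac{\overline{b_n}}nG(yn),\qquad\cS(G)=\sum_{m\ge1}\frac{|D(m)|^2}m.$$
We also put $G_\lambda(x)=G(x/\lambda)$, which is admissible at scale $\lambda Y$.
\end{defi}

\begin{prop}\label{step}
Assume (ii) or (iii). If $G$ is admissible at a scale $Y\in[M,TP]$, then $\cS(G)=\cS(G_s)+O(X^{-\delta})$.
\end{prop}

\begin{proof}[Proof in case (ii)]
Let $Q=NHP^{-10}$ and choose $i$ so that
$$H^2P^{-12}<U=P^{i+1}\le H^2P^{-11}.$$
Let $\bq,\bu$ be as in Proposition \ref{crt}. We claim that, for $\lambda\in\{1,s\}$ and every $G$ admissible at any scale $Y\ge M$,
\begin{equation}\label{claim}
\cS(G)=\E\sum_{c\ge1}\frac1c\Big|D^*\Big(\frac c{\lambda\bq}\Big)\Big|^2+O(X^{-\delta}).
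\end{equation}
This suffices, since the main term is the same for $G$ with $\lambda=s$ as for $G_s$ with $\lambda=1$.

Write $q=\lambda\bq$ and consider the sums
$$\cZ=\E\sum\frac{b_{n_1}\overline{b_{n_2}}}m\,G\Big(\frac m{n_1}\Big)\overline{G\Big(\frac m{n_2}\Big)},\qquad
\cZ^*=\E\sum\frac{q\,b_{n_1}\overline{b_{n_2}}}{cn_1n_2}\,G\Big(\frac{cn_2}q\Big)\overline{G\Big(\frac{cn_1}q\Big)},$$
both taken over the positive solutions $(m,c,n_1,n_2)$ of $mq=cn_1n_2+\bu$.

We evaluate $\cZ$ by fixing $m$. Since $Y\gtrsim N^2$, the terms with $n_1=n_2$ contribute $O(1/N)$, both to $\cZ$ and to $\cS(G)$. Hence
$$|\cZ-\cS(G)|\lesssim\frac1N+\frac1Y\sum_{m\le16Y}\frac{\|E_m\|}N.$$
Here $N/Q=P^{10}/H$ and $\kappa\le P^{22}H^{-3}+1/N$, so that $N\kappa^k\lesssim P^{22k}X^{-\varepsilon}+1/N$. By Proposition \ref{crt}, $\cZ=\cS(G)+O(X^{-\delta})$.

We evaluate $\cZ^*$ by fixing $q$ and $c\sim Yq/N^2$. We apply Lemma \ref{cayley} with $w=c$ and $j=0$, which is possible because $q/N\le16HP^{-9}$ and $P^i>H^2P^{-13}$. The modulus $q$ is good unless $\bq$ or $s\bq$ is exceptional, an event of probability $O((P/Q)^{1/2}\cL)$. The sum of $1/c$ over the relevant $c$ with $(c,q)>1$ is $O(1/P)$. Using the first part of the lemma in these cases and the second part otherwise, we see that $\cZ^*$ equals the right side of (\ref{claim}).

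Finally, every solution contributing to either sum has $m\sim Y$ and
$$\frac{cn_1n_2}{mq}=1+O\Big(\frac U{YQ}\Big)=1+O\Big(\frac1{TP}\Big).$$
Corresponding terms of $\cZ$ and $\cZ^*$ thus differ by $O(1/P)$ times $q|b_{n_1}b_{n_2}|/(cn_1n_2)$. The first part of Lemma \ref{cayley} gives $\cZ-\cZ^*\lesssim X^{o(1)}/P$, and (\ref{claim}) follows.
\end{proof}

\begin{proof}[Proof in case (iii)]
This time $c$ is random and $q$ is free. Choose $j$ and then $i$ so that
$$NHP^{-11}<Q=\frac{P^jN^2}Y\le NHP^{-10},\qquad\frac{YQ}{TP^2}<P^{i+1}\le\frac{YQ}{TP}.$$
As $Y\ge M\ge N$, both $i$ and $j$ are positive. For $\lambda\in\{1,s\}$ let
$$\cZ=\E\sum\frac{b_{n_1}\overline{b_{n_2}}}{n_1n_2}\,G_\lambda\Big(\frac m{n_1}\Big)\overline{G_\lambda\Big(\frac m{n_2}\Big)},\qquad
\cZ^*=\E\sum\frac{b_{n_1}\overline{b_{n_2}}}{n_1n_2}\,G\Big(\frac{\bv_jn_2}q\Big)\overline{G\Big(\frac{\bv_jn_1}q\Big)},$$
the sums being over the positive solutions $(m,q,n_1,n_2)$ of $mq=\lambda\bv_jn_1n_2+\bu_i$. We always have $\bu_i/(\bv_jn_1n_2)\lesssim1/(TP)$, so only $m\sim\lambda Y$ and $q\sim Q$ contribute.

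For such $m$ and $q$ our choices give
$$P^{i+j}\ge\frac{Q^2}{TP^3}\Big(\frac YN\Big)^2\gtrsim\frac{X^\varepsilon}{P^{27}}\max\Big(1,\frac mN\Big)^2,\qquad
P^i\gtrsim\frac{HQ}{NP^3}\gtrsim P^7\max\Big(1,\frac qN\Big)^2.$$
So Lemma \ref{cayley} applies to $\cZ$ with modulus $m$ and $w=\lambda$. After conditioning on $\bv_j$, it also applies to $\cZ^*$ with modulus $q$, $w=\lambda\bv_j$ and $0$ in place of $j$. In both cases, the reciprocals of the moduli that are not good or not coprime to $w$ add up to $O(P^{-1/4}\cL)$. Therefore
$$\cZ=\cS(G_\lambda)+O(X^{-\delta}),\qquad\cZ^*=\E\sum_{q\ge1}\frac{|D^*(\bv_j/q)|^2}q+O(X^{-\delta}).$$
As before, $\cZ-\cZ^*\lesssim X^{o(1)}/P$. Since the last main term does not depend on $\lambda$, the result follows.
\end{proof}

\begin{prop}\label{sample}
Assume (i), (ii) or (iii). If $G$ is admissible at scale $M$, then
$$\cS(G)=\int_0^\infty|D(y)|^2\frac{dy}y+O(X^{-\delta}).$$
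\end{prop}

\begin{proof}
At a scale $Y\ge TP$, the sum is a Riemann sum for the integral, with error $O(T/Y)=O(1/P)$. This covers (i). In the other cases we reach such a scale after $O(1/\eta)$ applications of Proposition \ref{step}, and replacing $G$ by $G_s$ does not change the integral.
\end{proof}

\section{The proof of Theorem \ref{typeII}}

Norms and convolutions are now taken on the multiplicative group $(0,\infty)$ with measure $dx/x$, and $\widehat F(t)=\int F(x)x^{-it}\,dx/x$.

Let $\gamma>0$ be small compared with $\theta$, $\varepsilon$ and the saving $\delta$ of Proposition \ref{sample}. Let $\cU_0$ be the set of $|t|\le X$ with $|B(t)|>X^{-\gamma}$, and let $\cU$ be its $X^\gamma$-neighbourhood. The discrete mean value theorem, applied to $B^{\lceil1/\varepsilon\rceil}$, shows that $\cU$ is covered by $X^{O(\gamma)}$ unit intervals. We first prove that
\begin{equation}\label{off}
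\int_{[-T,T]\setminus\cU}|A(t)B(t)|^2\,dt\lesssim X^{-\gamma+o(1)}.
\end{equation}

Let $\nu$ be the measure that places mass $a_m\overline{b_n}/(mn)$ at $m/n$ for each pair $(m,n)$, so that $\widehat\nu=A\overline B$. Fix a smooth even probability density $K_0$ supported in $[-1,1]$, and put $K(x)=TK_0(T\log x)$ and $F=\nu*K$. Then $\widehat K\ge1/2$ on $[-T,T]$. If $\Pi$ is the orthogonal projection that removes the frequencies in $\cU$, the left side of (\ref{off}) is therefore $O(\|\Pi F\|_2^2)$.

Consider the pairs whose greatest common divisor lies in $[E,2E)$. There are $O(X/E)$ of them, at most $O(E)$ give the same fraction, and the logarithms of distinct fractions are $\gtrsim E^2/X$ apart. Their contribution to $F$ thus has $L^1$ norm $O(X^{o(1)}/E)$ and supremum $O(X^{o(1)}(E/H+1/E))$. Separating $E\le H$ from $E>H$, we can write $F=F_0+F_1$ with
$$\|F_0\|_1+\|F_0\|_\infty\lesssim X^{o(1)},\qquad\|F_1\|_2\lesssim X^{o(1)}H^{-1/2}.$$

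Let $V$ be a fixed smooth function supported in $[1/8,8]$ and equal to $1$ on $[1/2,2]$. Set
$$G(x)=V(Nx/M)\,(K*\Pi F_0)(x),$$
and define $D$ and $\cS(G)$ as in the previous section. The cutoff equals $1$ on the support of $\nu$, so
$$\|\Pi F\|_2^2=\langle F,\Pi F_0\rangle+\langle F,\Pi F_1\rangle=\sum_m\frac{a_m}m\overline{D(m)}+O(X^{o(1)}H^{-1/2}).$$
The last sum is $O(X^{o(1)}\cS(G)^{1/2})$. Since $\cU$ has measure at most $X^{O(\gamma)}$, we have $\|\Pi F_0\|_\infty\le X^{O(\gamma)}$. Hence $G$ is $X^{O(\gamma)}$ times a function admissible at scale $M$. After normalising the $b_n$, Proposition \ref{sample} gives
$$\cS(G)=\frac1{2\pi}\int_{-\infty}^\infty|B(t)\widehat G(t)|^2\,dt+O(X^{O(\gamma)-\delta}).$$
The transform of $K*\Pi F_0$ vanishes on $\cU$ and decays rapidly beyond $T$, and $\widehat V$ decays rapidly. So $\cU_0$ and the range $|t|>X$ contribute $O(1/X)$ to this integral. Elsewhere $|B|\le X^{-\gamma}$, while $\|G\|_2\lesssim X^{o(1)}$. We conclude that $\cS(G)\lesssim X^{-2\gamma+o(1)}$, which proves (\ref{off}).

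On $\cU$ we use the Hal\'asz--Montgomery inequality \cite[Theorem 9.6]{IK}. For $1$-separated points $t_1,\dots,t_R\in[-T,T]$, it gives
$$\sum_{r\le R}|A(t_r)|^2\lesssim(M+RT^{1/2})\,\cL\sum_m\frac{|a_m|^2}{m^2}.$$
As $M\gtrsim(TH)^{1/2}$, the integral of $|A|^2$ over $\cU\cap[-T,T]$ is $O(\cL^{O(1)})$.

Take $\sigma=2l/(l+1)$ with $l$ a large integer. The mean value theorem gives $\int_{-T}^T|B|^{2l}\lesssim\cL^{O(1)}$, so by H\"older's inequality $\cU$ contributes $O(\cL^{O(1)})$ to (\ref{Lp}). By H\"older's inequality and (\ref{off}), its complement contributes $O(T^{1/(l+1)}X^{-\gamma/2+o(1)})=O(1)$. This completes the proof.

\section{A minorant for the primes}

We now turn to the setting of Theorem \ref{main}. Fix $\theta_0$ with $1/63<\theta_0<\min(\theta,1/50)$, put $T=X^{1-\theta_0}$, and let $\varepsilon$ be small compared with $\theta_0-1/63$. Theorem \ref{typeII} will be applied with $\theta_0$ in place of $\theta$. Fix a smooth function $W$ supported in $[1/2,4]$ and equal to $1$ on $[1,3]$, and a constant $\sigma<2$ sufficiently close to $2$.

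\begin{defi}
A divisor bounded sequence $f$ is \emph{regular} if, for every character $\psi$ modulo $q_0$,
$$\int_{-T}^T\Big|\sum_nf(n)\psi(n)W(n/X)n^{-1-it}\Big|^\sigma dt\lesssim\cL^{O(1)}.$$
\end{defi}

By H\"older's inequality, a bound $O(X^{-\delta})$ for the corresponding mean square implies regularity. By Minkowski's inequality, regularity is preserved by sums and integrals of total weight $\cL^{O(1)}$. We may therefore split variables dyadically, and use Perron's formula to separate boundedly many inequalities between products of integers of size $X^{O(1)}$ (see \cite[Section 3.2]{H2}). This only multiplies the coefficients by bounded factors, up to a negligible error. Likewise, after separating $W$ by Mellin inversion, a convolution that meets the hypotheses of Theorem \ref{typeII} is regular.

For Type I sums we need Watt's theorem \cite{Wa2}, as extended to characters in \cite[Theorem 2]{HWW}. For $\psi$ of fixed modulus, it states that
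\begin{equation}\label{watt}
\int_{-T}^T|L(\tfrac12+it,\psi)|^4\Big|\sum_{m\le R}c_m\psi(m)m^{-it}\Big|^2dt\lesssim T^{1+o(1)}R\Big(1+\frac{R^2}{T^{1/2}}\Big)\max_m|c_m|^2.
\end{equation}

Let $z=(4X)^{1/7}$, and let $\beta$ be the indicator function of the integers with no prime factor up to $z$. Such an integer $n\le4X$ has at most six prime factors.

\begin{lema}\label{sift}
Let $\alpha_1,\alpha_2$ be divisor bounded and supported in $[M_1,2M_1]$ and $[M_2,2M_2]$, where $M_2\lesssim X^{1/5}$. If $M_1^2M_2\lesssim X^{1+2\varepsilon}$, then $\alpha_1*\alpha_2*1$ is regular. If $M_1^2M_2\lesssim X$, then so is $\alpha_1*\alpha_2*\beta$.
\end{lema}

\begin{proof}
Put $A_e(t)=\sum_m\alpha_e(m)\psi(m)m^{-1/2-it}$. For the first claim we apply Mellin inversion to $W$ and move the contour to the critical line. The pole, if there is one, contributes $O(\cL^{O(1)}(1+|t|)^{-2})$. Up to a negligible error, the remaining part has square integral on $[-T,T]$ at most a constant times
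$$\frac1X\int_{-2T}^{2T}|L(\tfrac12+it,\psi)A_1A_2|^2\,dt\le\frac1X\Big(\int_{-2T}^{2T}|L|^4|A_2|^2\Big)^{1/2}\Big(\int_{-2T}^{2T}|A_1^2A_2|^2\Big)^{1/2}.$$
As $M_2\le T^{1/4}$, (\ref{watt}) and the mean value theorem bound this by $X^{\varepsilon-\theta_0/2+o(1)}$.

For the second claim, write $\beta(n)=\sum\mu(d)$, summed over the divisors $d$ of $n$ with no prime factor above $z$. The terms with $d\le X^\varepsilon$ are covered by the first claim, on absorbing $d$ into $\alpha_1$. If $d>X^\varepsilon$, we multiply its prime factors in decreasing order until the product $d_1$ first exceeds $X^\varepsilon$, and write $d=d_1d_2$. The only condition linking $d_1$ and $d_2$ compares the least prime factor of $d_1$ with the greatest prime factor of $d_2$, and we separate it.

Either $d_1\le X^{2\varepsilon}$, or $d_1$ is a prime not exceeding $z$. We apply Theorem \ref{typeII} with $n=d_1$. In the first case we use (i). In the second we use (ii) with $k=3$, which is allowed since $9\theta_0>1/7$.
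\end{proof}

Let $t_-(n)$ count the triples of primes $p_1>p_2>p_3>z$ dividing $n$ with $p_1p_2p_3<X^{10/21}$. Let $t_+(n)$ count those with
$$p_1p_2p_3>X^{11/21}\quad\text{and}\quad p_1^3p_2p_3\le4X.$$
We define
$$\mathcal M(n)=\sum_{d\mid n,\ d\le X^{1/2}}\mu(d),\qquad\rho_0=\beta\cdot(\mathcal M-4t_--6t_+).$$
Our minorant $\rho$ is the restriction of $\rho_0$ to the set $\mathcal R$ of squarefree integers of $[X/2,4X]$ with no divisor in $[X^{10/21},X^{11/21}]$.

\begin{lema}\label{reg}
The sequence $\rho$ is regular.
\end{lema}

\begin{proof}
Since $\beta$ is completely multiplicative, $\beta\cdot(\alpha*1)=(\beta\alpha)*\beta$ for any $\alpha$. So $\beta\mathcal M$ and $\beta t_-$ are regular by Lemma \ref{sift} with $M_2=1$. For $\beta t_+$ we separate the variables, and assign $p_1p_2$ to $\alpha_1$ and $p_3$ to $\alpha_2$. The lemma applies because $p_3^5\le(p_1p_2)^2p_3\le4X$. Hence $\rho_0$ is regular.

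On $[X/2,4X]$ the difference $\rho_0-\rho$ is bounded. Its support contains $O(X/z)$ integers that are not squarefree, and by the mean value theorem these contribute $O(1/z)$ to the mean square. On the other integers $n=p_1\cdots p_r$, with $p_1>\dots>p_r>z$, it is a linear combination of boundedly many indicator functions. Each is given by boundedly many inequalities between monomials in the $p_l$ and constants, and places a specified subproduct in $[X^{10/21},X^{11/21}]$.

After separating the variables, we are left with convolutions of two sequences of lengths $\gtrsim X^{10/21}$, both supported where $\beta=1$. Since $20/21+3\theta_0>1$, Theorem \ref{typeII}(iii) applies.
\end{proof}

\begin{lema}\label{minor}
Let $\mathcal E$ be the set of products of three primes of $(z,X^{10/21})$. For $X/2\le n\le4X$,
$$0\le1_{n\text{ prime}}-\rho(n)\le2\cdot1_{\mathcal E}(n)+\beta(n)\big(\tfrac92t_-(n)+6t_+(n)\big).$$
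\end{lema}

\begin{proof}
We have $\rho=1$ on primes, so we may assume that $n\in\mathcal R$, that $\beta(n)=1$, and that $n$ has $2\le r\le6$ prime factors. For every $d\mid n$, exactly one of $d$ and $n/d$ is at most $X^{1/2}$. If $r$ is even, this symmetry gives $\mathcal M(n)=0$. If $r=3$, then $\mathcal M(n)=-2$ when $n\in\mathcal E$, and $\mathcal M(n)=0$ otherwise. The claim follows in these cases.

Let $r=5$. Every prime factor is then $O(X^{3/7})$. Writing $t=t_-(n)$, exactly $t$ triples and $10-t$ pairs of prime factors have product at most $X^{1/2}$. So
$$\mathcal M(n)=1-5+(10-t)-t=6-2t.$$
If $t\ge1$, this is at most $4t$. If $t=0$, the three smallest prime factors are counted by $t_+(n)$. In both cases $\rho(n)\le0$. On the other hand, any two of the $t$ pairs with product above $X^{11/21}$ must share a prime. Hence $t\le4$ and $\mathcal M(n)\ge-t/2$, which gives the upper bound.
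\end{proof}

\section{The proof of Theorem \ref{main}}

Write $f(n)=\rho(n)W(n/X)1_{n\equiv a\ (\mathrm{mod}\ q_0)}$ and, for $0<\Delta<1/10$,
$$R(t)=\sum_nf(n)n^{-1-it},\qquad S_\Delta(x)=\frac1\Delta\sum_{x<n\le xe^\Delta}\frac{f(n)}n.$$
Let $T_0$ be a large fixed power of $\cL$. We will compare the long average with $\Delta_0=T_0^{-2}$ to the short average with $\Delta_1=\log(1+H/(2X))$.

\begin{lema}\label{long}
For every $x\in[X,2X]$ we have $S_{\Delta_0}(x)\ge0.016/(\varphi(q_0)\cL)$.
\end{lema}

\begin{proof}
We use Lemma \ref{minor} and the prime number theorem for the modulus $q_0$. A triple counted by $t_\pm(n)$ leaves a cofactor of size $X^y$ with $y\ge2/5+o(1)$. At that size $\beta$ has density $(7\omega(7y)+o(1))/\cL$, shared equally among the reduced classes, where $\omega$ is Buchstab's function. On $[2,\infty)$ this function is at most $0.5672<4/7$. Therefore
$$\varphi(q_0)\cL\,S_{\Delta_0}(x)\ge1-2I_0-4\big(\tfrac92I_-+6I_+\big)+o(1).$$
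Here $I_0$ is the integral of $dv\,dw/(uvw)$ over $1/7\le w\le v\le u\le10/21$, with $u=1-v-w$. The numbers $I_-$ and $I_+$ are the integrals of $du\,dv\,dw/(uvw)$ over the points with $1/7\le w\le v\le u$ that satisfy, respectively,
$$u+v+w\le\tfrac{10}{21}\qquad\text{and}\qquad u+v+w\ge\tfrac{11}{21},\quad3u+v+w\le1.$$

Integrating in $v$, and then numerically, we find
$$I_0=\int_{1/7}^{11/42}\frac{\log\frac{10}{11-21w}}{w(1-w)}\,dw+\int_{11/42}^{1/3}\frac{\log\frac{1-2w}w}{w(1-w)}\,dw<0.291+0.107=0.398.$$
The region defining $I_-$ has volume $21^{-3}/36$ and the integrand is at most $7^3$, so $I_-\le1/972$.

The region defining $I_+$ is the union of two tetrahedra with the common vertices
$$\big(\tfrac5{21},\tfrac17,\tfrac17\big),\qquad\big(\tfrac{11}{63},\tfrac{11}{63},\tfrac{11}{63}\big),\qquad\big(\tfrac3{14},\tfrac3{14},\tfrac17\big).$$
Their remaining vertices are $(\frac4{21},\frac4{21},\frac17)$ and $(\frac15,\frac15,\frac15)$, and their volumes are $1/83349$ and $4/138915$. The integrand is convex, so its mean on a tetrahedron is at most its mean on the four vertices. These vertex means are below $185$ and $168$, respectively, which gives $I_+<0.00706$. Finally,
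$$1-0.796-4\big(\tfrac{4.5}{972}+0.04236\big)>0.016.\qedhere$$
\end{proof}

We next need a pointwise bound for $R$. Fix all the prime factors of $n$ except the largest one, $p$. Then $\rho(n)$ is a bounded step function of $p$ with boundedly many steps. The Vinogradov--Korobov zero-free region for the characters $\psi$ modulo $q_0$ gives
$$\sum_{p\in J}\psi(p)p^{-1-it}\lesssim1/T_0\qquad(T_0\le|t|\le X)$$
for every interval $J\subseteq[z,4X]$. Hence $R(t)\lesssim\cL^{O(1)}/T_0$ in this range. Together with Lemma \ref{reg}, this yields
\begin{equation}\label{mid}
\int_{T_0\le|t|\le T}|R(t)|^2\,dt\lesssim\cL^{O(1)}T_0^{\sigma-2},
\end{equation}
where the exponent of $\cL$ does not depend on the choice of $T_0$.

We have $\widehat{S_\Delta}(t)=R(t)k_\Delta(t)$, with $k_\Delta(t)=(e^{i\Delta t}-1)/(i\Delta t)$. By Plancherel's theorem,
$$\frac1X\int_X^{2X}|S_{\Delta_1}(x)-S_{\Delta_0}(x)|^2\,dx\lesssim\int_{-\infty}^\infty|R(t)|^2\,|k_{\Delta_1}(t)-k_{\Delta_0}(t)|^2\,dt.$$
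For $|t|\le T_0$ we have $R(t)\lesssim1$ and $k_{\Delta_1}-k_{\Delta_0}\lesssim1/T_0$, so this range contributes $O(1/T_0)$. The range $T_0\le|t|\le T$ is covered by (\ref{mid}). For $|t|>T$ we use $|k_\Delta(t)|\le2/(\Delta|t|)$ and the mean value theorem on dyadic intervals, obtaining $O((\Delta_1T)^{-2})=O(X^{2\theta_0-2\theta})$.

If $T_0$ is a sufficiently large power of $\cL$, the total is $O(\cL^{-C-2})$. By Chebyshev's inequality and Lemma \ref{long}, we then have
$$S_{\Delta_1}(x)\ge\frac{0.015}{\varphi(q_0)\cL}$$
for every $x\in[X,2X]$ outside a set of measure $O(X\cL^{-C})$. Since $xe^{\Delta_1}\le x+H$, Lemma \ref{minor} shows that for each such $x$ the number of primes congruent to $a$ modulo $q_0$ in $(x,x+H]$ is at least
$$\Delta_1X\,S_{\Delta_1}(x)\ge\frac H{200\,\varphi(q_0)\cL}.$$
This proves Theorem \ref{main}.

\end{document}
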